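\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Invariant complex Finsler metrics and hyperbolicity of Siegel modular varieties at a level independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A_g(n)$ be the moduli space of principally polarized complex abelian varieties of dimension $g$ with a full level $n$ structure. In this paper, its Satake compactification is proved to be Kobayashi hyperbolic, with all subvarieties of general type, for every $g$ and every $n\geq 9$. Earlier results of this kind require $n>6g$. Both statements fail for $n\leq 6$, and we obtain the exact range $n\geq 7$ when $g\leq 11$. We also prove that the level of a nonconstant abelian variety over the function field of a complex curve is bounded in terms of the genus of the curve alone, whatever the dimension of the abelian variety. The starting point is a family of non-quadratic invariant Finsler pseudometrics on the classical domain of type $II$, which we twist by the logarithmic mean of the Riemann theta function.
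\end{abstract}

\section{Introduction and main results}

The compactified modular curve $X(n)$ has genus at least two exactly when $n\geq 7$. Its analogue in higher dimension is built from the Siegel upper half space $\mathfrak{H}_g$, which is biholomorphic to the classical domain $\mathfrak{R}_{II}(g)$. Let $\Gamma(n)$ be the kernel of $\Sp(2g,\mathbb{Z})\to\Sp(2g,\mathbb{Z}/n)$, let $\A_g(n)=\Gamma(n)\backslash\mathfrak{H}_g$, and let $\A_g(n)^*$ be its Satake compactification. For $n\geq 3$ the open variety $\A_g(n)$ is covered by a bounded domain, hence is hyperbolic. Curves which are allowed to meet the boundary are much harder to control.

A. M. Nadel \cite{Nadel} proved that every entire curve lies in the boundary once $n$ exceeds a bound quadratic in $g$, and E. Rousseau \cite{Rousseau} obtained Kobayashi hyperbolicity modulo the boundary for $n>6g$. Y. Brunebarbe \cite{Brunebarbe} proved that all subvarieties of $\A_g(n)$ are of general type once $n$ exceeds a bound linear in $g$. We refer to B. Cadorel \cite{Cadorel} for refinements, and to D. Abramovich and A. V\'arilly-Alvarado \cite{AV} for the arithmetic motivation. The best bound known to us which covers all subvarieties is again $n>6g$. Since the obvious obstructions stop at $n=6$, one is led to the following question.

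\medskip
\textbf{Question 1}\quad Is there a level $n$ such that, for all $g$ at once, $\A_g(n)^*$ is hyperbolic and has only subvarieties of general type?
\medskip

For curves of higher genus, J. Noguchi \cite{Noguchi} bounded the level of nonconstant abelian varieties of a given dimension over a given function field. J.-M. Hwang and W.-K. To \cite{HT} made the bound depend only on the dimension and on the genus of the base, and in \cite{Brunebarbe} the genus is replaced by the gonality. All these bounds depend on the dimension.

\medskip
\textbf{Question 2}\quad Is the level of a nonconstant abelian variety over the function field of a curve of genus $q$ bounded in terms of $q$ alone?
\medskip

We answer both questions affirmatively. Our starting point is the work of X. Ge and C. Zhong \cite{GZ}. They replace the Bergman metric of a classical domain by non-quadratic symmetric functions of the singular values of a tangent vector, and compute the curvature at the origin. For $\tau\in\mathfrak{H}_g$ with $Y=\mathrm{Im}\,\tau$ and a complex symmetric matrix $V$, let $x_1,\dots,x_g\geq 0$ be the eigenvalues of $\frac14Y^{-1}VY^{-1}\overline{V}$. The metrics of \cite{GZ} are made from the power sums of the $x_j$. We use instead the elementary symmetric functions
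\begin{equation}\label{Ek}
\E_k(\tau;V):=\sum_{j_1<\dots<j_k}x_{j_1}\cdots x_{j_k},\qquad F_k^2(\tau;V):=\sqrt[k]{\E_k(\tau;V)},
\end{equation}
and we adapt $k$ to the curve under study. Our results are the following.

\begin{theorem}\label{main1}
Suppose that $n\geq 9$ and $g$ is arbitrary, or that $n\geq 7$ and $g\leq 11$. Then:

(1) $\A_g(n)^*$ is Kobayashi hyperbolic;

(2) every toroidal compactification of $\A_g(n)$ is Kobayashi hyperbolic modulo its boundary.
\end{theorem}

This follows from Proposition \ref{moment} and Theorem \ref{hyp}.

\begin{theorem}\label{main2}
(1) For $g$ and $n$ as in Theorem \ref{main1}, every irreducible subvariety of $\A_g(n)^*$ is of general type.

(2) Let $U$ be a smooth complex variety which carries an abelian scheme, of any dimension, with generically injective Kodaira--Spencer map. If the local system of $n$-torsion points is constant for some $n\geq 9$, then the smooth projective models of $U$ are of general type.
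\end{theorem}

This follows from Proposition \ref{moment}, Theorem \ref{gt} and Remark \ref{zarhin}.

\begin{theorem}\label{main3}
For every $q\geq 0$ there is an integer $n(q)$, with $n(0)=n(1)=9$, such that the following hold for all $n\geq n(q)$:

(1) for every $g$, each holomorphic map from a compact Riemann surface $C$ of genus $q$ to $\A_g(n)^*$ is constant;

(2) an abelian variety of any dimension over $\mathbb{C}(C)$, all of whose $n$-torsion points are rational, is constant, that is, it comes by base change from $\mathbb{C}$.
\end{theorem}

This follows from Theorem \ref{main1}, Theorem \ref{genus} and Remark \ref{zarhin}.

\begin{remark}
For $n\leq 6$, the map $\tau\mapsto\diag(\tau,i,\dots,i)$ induces a nonconstant map from the rational or elliptic curve $X(n)$ to $\A_g(n)^*$. Thus Theorem \ref{main1} and Theorem \ref{main2}(1) are sharp for $g\leq 11$. For larger $g$ they leave only the levels $7$ and $8$ undecided. We do not compute $n(q)$ for $q\geq 2$, and we do not know whether the genus can be replaced by the gonality in Theorem \ref{main3}.
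\end{remark}

\begin{remark}
The dimension disappears for the following reason. Along a curve whose derivative has generic rank $k$, the Laplacian of $\log\E_k$ is at least $2\E_1$, whatever $g$ and $k$ are. At a boundary point of toric rank $r$, the function $\E_k$ has a pole of order at most $2r$. The mean of the theta function behaves like a cusp form of weight one which vanishes there to order at least $nr/(2\pi e)$. Both orders are proportional to $r$, and comparing them gives the condition $n>\pi e=8.53\ldots$.
\end{remark}

\begin{remark}
Several ingredients are known. Twisting a metric by a cusp form is the method of \cite{Nadel,Rousseau}. The determinant of the Kodaira--Spencer map is a standard tool for Arakelov inequalities, see \cite{JZ}. The mean of the theta function occurs in the study of Faltings heights by P. Autissier \cite{Autissier}, and its tropical counterpart in the height formula of R. de Jong and F. Shokrieh \cite{dJS}. Proposition \ref{pseff} is a geometric form of their lower bound for the Faltings height. General implications from hyperbolicity to positivity of the canonical bundle have recently been announced in \cite{OAI,QT}; we do not use them.
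\end{remark}

\section{Invariant complex Finsler metrics on the Siegel upper half space}

In this section we estimate the curvature of the pseudometrics $F_k$, recall the behavior of period maps at the boundary, and construct the twisting factor. We assume throughout that $n\geq 3$. We write $N[x]={}^{t}xNx$, and $\Delta=\partial^2/\partial t\partial\bar t$ for a complex variable $t$.

\subsection{The curvature of $F_k$}

The Cayley transform $Z=(\tau-iI)(\tau+iI)^{-1}$ maps $\mathfrak{H}_g$ onto $\mathfrak{R}_{II}(g)=\{Z={}^tZ:I-Z\overline Z>0\}$. In this model
\[
\E_k(Z;V)=\tr\Lambda^k\left[(I-Z\overline Z)^{-1}V(I-\overline ZZ)^{-1}\overline V\right].
\]
The numbers $x_j$, hence the functions $\E_k$, are invariant under $\Sp(2g,\mathbb{R})$; cf.\ \cite[Section 3.3]{GZ}. The Hermitian metric $\E_1$ is a multiple of the Bergman metric, and along a holomorphic curve $\tau(t)$ we have
\begin{equation}\label{E1}
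\E_1(\tau;\tau')=-\Delta\log\det Y .
\end{equation}
The function $F_k$ vanishes exactly on the vectors of rank less than $k$.

\begin{proposition}\label{curv}
Let $\tau(t)$ be a holomorphic curve in $\mathfrak{H}_g$. At every point where $\tau'$ has rank exactly $k\geq1$,
\[
\Delta\log\E_k(\tau;\tau')\geq 2\E_1(\tau;\tau')\geq 2kF_k^2(\tau;\tau').
\]
\end{proposition}

\begin{proof}
We work in $\mathfrak{R}_{II}(g)$ at $t=0$. By invariance we may assume that $Z(0)=0$ and $Z'(0)=V=\diag(s_1,\dots,s_k,0,\dots,0)$ with $s_j>0$. Then $(I-Z\overline Z)^{-1}$ and $(I-\overline ZZ)^{-1}$ are both equal to $I+|t|^2V^2+O(|t|^3)$. The matrix $M(t)=\Lambda^kZ'(t)$ is holomorphic and symmetric, and the only nonzero entry of $M(0)$ is the diagonal entry indexed by $\{1,\dots,k\}$. With the Hilbert--Schmidt norm we therefore get
\[
\E_k(Z;Z')=\|M(t)\|^2\Big(1+2|t|^2\sum_js_j^2\Big)+O(|t|^3).
\]
Since $\log\|M\|^2$ is subharmonic, the first inequality follows. The second is the inequality between the arithmetic and geometric means of $s_1^2,\dots,s_k^2$.
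\end{proof}

\subsection{Period maps near the boundary}

Let $W$ be a complex manifold, $D=\sum D_i$ a simple normal crossing divisor, and $f:W\setminus D\to\A_g(n)$ a holomorphic map. We use the following standard facts \cite{FC,Schmid}.

\medskip
(P1) The local monodromies are unipotent. Near a smooth point of $D=\{t=0\}$, after applying an element of $\Sp(2g,\mathbb{Z})$, the multivalued lift of $f$ has the form
\begin{equation}\label{orbit}
\tau=\frac{\log t}{2\pi i}N+\tau_0,\qquad N=\begin{pmatrix}N_1&0\\0&0\end{pmatrix}.
\end{equation}
Here $N_1$ is a positive definite symmetric $r\times r$ matrix with entries in $n\mathbb{Z}$. The matrix $\tau_0$ is holomorphic across $D$, and the lower right block of size $g-r$ of $\mathrm{Im}\,\tau_0$ is positive definite. The integer $r\geq 0$ is the \emph{toric rank}. If $r=0$, then $f$ extends there with values in $\A_g(n)$. We denote by $r_i$ the toric rank along $D_i$, and put $R=\sum r_iD_i$.

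(P2) The Hodge bundle has a canonical extension $E$ to $W$. In the situation of \eqref{orbit} it is framed by the differentials $dz_1,\dots,dz_g$ of $\mathbb{C}^g/(\mathbb{Z}^g+\tau\mathbb{Z}^g)$. In this frame the Hodge metric is a constant multiple of $Y$, and $d\tau$ represents a symmetric morphism
\[
\vartheta:E\to E^*\otimes\Omega^1_W(\log D).
\]
Put $\lambda=\det E$. If $W$ is projective, then $E$ is nef \cite{Kawamata}, and $\lambda$ is the pull-back of an ample line bundle on $\A_g(n)^*$ by the extension of $f$.

(P3) The projective variety $\A_g(n)^*$ is a finite union of locally closed strata, each isomorphic to some $\A_{g'}(n)$ with $0\leq g'\leq g$.

\medskip
Put $L=-\frac1{2\pi}\log|t|$. By (P1), there are locally constants $L_0,\varepsilon>0$ such that for small $t$
\begin{equation}\label{Ybound}
Y\geq (L-L_0)N+\varepsilon I,\qquad Y=O(L).
\end{equation}
In particular $Y^{-1}$ is bounded. When $W$ is a curve, only $r$ rows of $\tau'$ have a pole, and these poles are simple. Every minor of $\tau'$ is then $O(|t|^{-r})$, so that
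\begin{equation}\label{pole}
\E_k(\tau;\tau')=O(|t|^{-2r})\qquad\text{for all }k.
\end{equation}

\subsection{The logarithmic mean of the theta function}

\begin{definition}
For a positive semidefinite real symmetric matrix $N$ of size $r$, set
\[
\mathcal I(N):=\int_{[0,1]^r}\inf_{m\in\mathbb{Z}^r}N[m+a]\,da .
\]
Let $\kappa_g$ be the infimum of $\mathcal I(N)/r$ over all positive definite integral symmetric matrices $N$ of size $r$, with $1\leq r\leq g$.
\end{definition}

The sequence $\kappa_g$ is nonincreasing, and the matrix $N$ in \eqref{orbit} satisfies
\begin{equation}\label{IN}
\mathcal I(N)=\mathcal I(N_1)\geq n\kappa_gr .
\end{equation}
The next estimates come from the theory of lattice quantizers \cite[Chapters 2 and 21]{CS}.

\begin{proposition}\label{moment}
We have $\kappa_g\geq 1/(2\pi e)$ for all $g$, and $\kappa_{11}>1/14$. Consequently $n\kappa_g>1/2$ under the hypotheses of Theorem \ref{main1}.
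\end{proposition}

\begin{proof}
Consider a lattice in Euclidean $\mathbb{R}^r$ with integral Gram matrix $N$. Its Voronoi cell has volume $\sqrt{\det N}\geq1$, and $\mathcal I(N)$ is the mean of $|x|^2$ over this cell. By Jensen's inequality,
\[
\exp(-\pi e\,\mathcal I(N))\leq\int_{\mathbb{R}^r}\exp(-\pi e|x|^2)\,dx=e^{-r/2}.
\]
This proves the first assertion.

Comparing the cell with a ball of the same volume gives
\[
\frac{\mathcal I(N)}r\geq G_r(\det N)^{1/r},\qquad G_r=\frac{\Gamma(\frac r2+1)^{2/r}}{(r+2)\pi}.
\]
Direct evaluation shows that $G_r>0.068$ for $r\leq 11$. So if $r\leq 11$ and $\det N\geq2$, then $\mathcal I(N)/r>0.068\cdot2^{1/11}>0.072>1/14$. An integral lattice of determinant one and rank $r\leq11$ is isometric to $\mathbb{Z}^r$ or to $E_8\oplus\mathbb{Z}^{r-8}$ \cite[Chapter 16]{CS}. The quantity $\mathcal I$ is additive under orthogonal sums. The ratio $\mathcal I/r$ equals $1/12$ for $\mathbb{Z}$, and $929/12960$ for $E_8$ \cite[Chapter 21]{CS}. Both values exceed $1/14$.
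\end{proof}

For $a,b\in\mathbb{R}^g$, let
\[
\theta_{a,b}(\tau)=\sum_{m\in\mathbb{Z}^g}\exp\big(\pi i\,\tau[m+a]+2\pi i\,{}^t(m+a)b\big),
\]
and define
\[
h(\tau):=\int_{[0,1]^{2g}}\log|\theta_{a,b}(\tau)|^2\,da\,db,\qquad H(\tau):=h(\tau)+\tfrac12\log\det Y .
\]

\begin{proposition}\label{theta}
(1) The function $h$ is finite and plurisubharmonic on $\mathfrak{H}_g$.

(2) The function $H$ is $\Sp(2g,\mathbb{Z})$-invariant, and $H\leq0$.

(3) In the situation of \eqref{orbit}, $h(\tau)\leq n\kappa_gr\log|t|+O(1)$ as $t\to0$.
\end{proposition}

\begin{proof}
We have $|\theta_{a,b}(\tau)|=e^{-\pi Y[a]}|\theta(\tau,\tau a+b)|$, where $\theta(\tau,\cdot)\not\equiv0$ is the Riemann theta function. Hence the integral is finite. The integrands are plurisubharmonic in $\tau$ and locally uniformly bounded above, which gives (1).

By the theta transformation formula \cite[Section 8.6]{BL}, an element of $\Sp(2g,\mathbb{Z})$ changes the function $(\det Y)^{1/2}|\theta_{a,b}(\tau)|^2$ only by an affine automorphism of the torus of characteristics $(a,b)\in\mathbb{R}^{2g}/\mathbb{Z}^{2g}$. Hence $H$ is invariant. Parseval's identity gives
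\begin{equation}\label{parseval}
\int_{[0,1]^g}|\theta_{a,b}(\tau)|^2\,db=\sum_me^{-2\pi Y[m+a]}.
\end{equation}
The integral of the right hand side over $a$ is $\det(2Y)^{-1/2}$, so Jensen's inequality yields $H\leq0$.

Finally, by \eqref{Ybound} the right hand side of \eqref{parseval} is at most
\[
\exp\Big(-2\pi(L-L_0)\inf_mN[m+a]\Big)\sum_me^{-2\pi\varepsilon|m+a|^2}.
\]
Applying Jensen's inequality in $b$ and integrating in $a$, we get $h\leq-2\pi L\,\mathcal I(N)+O(1)$. Now (3) follows from \eqref{IN}.
\end{proof}

\begin{proposition}\label{pseff}
If $W$ is projective, then the class $\lambda-n\kappa_gR$ is pseudoeffective.
\end{proposition}

\begin{proof}
The invariance of $H$ says that $h$ transforms like the logarithm of the modulus of a modular form of weight one. Thus $h$ is the plurisubharmonic weight of a singular metric $|\cdot|^2e^{-2h}$ on $\lambda$ over $W\setminus D$. By Proposition \ref{theta}(3), $h-n\kappa_gr_i\log|t|$ is bounded above near the smooth points of $D$ lying on $D_i$, so it extends plurisubharmonically across them. Plurisubharmonic functions also extend across analytic sets of codimension two. We obtain a closed positive current in the class $\lambda-n\kappa_gR$.
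\end{proof}

\section{Hyperbolicity of Siegel modular varieties}

\subsection{Kobayashi hyperbolicity of $\A_g(n)^*$}

\begin{theorem}\label{hyp}
If $n\kappa_g>1/2$, then $\A_g(n)^*$ is Kobayashi hyperbolic, and every toroidal compactification of $\A_g(n)$ is Kobayashi hyperbolic modulo its boundary.
\end{theorem}

\begin{proof}
By Brody's theorem for compact complex spaces \cite[Section 3.6]{Kobayashi}, the first assertion amounts to the absence of nonconstant holomorphic maps $f:\mathbb{C}\to\A_g(n)^*$. Suppose that $f$ is such a map. By (P3), there is a closed discrete set $S\subset\mathbb{C}$ such that $f$ maps $\mathbb{C}\setminus S$ into one stratum and $S$ outside it. Since $\kappa_g$ is nonincreasing, we may rename this stratum $\A_g(n)$. The toric rank at each point of $S$ is positive.

Let $k\geq1$ be the maximal rank of $\tau'$ for the local lifts $\tau$ of $f$. Choose $c$ with $2/(n\kappa_g)<c<4$, and put
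\[
u=\log\E_k(\tau;\tau')+cH(\tau).
\]
This function is single valued on $\mathbb{C}\setminus S$. Let $S'$ be the closed discrete subset of $\mathbb{C}\setminus S$ where the rank drops. Outside $S\cup S'$, Proposition \ref{curv}, \eqref{E1} and Proposition \ref{theta} give, in the sense of distributions,
\begin{equation}\label{liouville}
\Delta u\geq\Big(2-\frac c2\Big)\E_1\geq\Big(2-\frac c2\Big)kF_k^2\geq\Big(2-\frac c2\Big)ke^{u/k}.
\end{equation}
The last step uses $H\leq 0$. At the points of $S'$ we have $u\to-\infty$. At a point of $S$ with toric rank $r$ and local coordinate $t$, \eqref{Ybound}, \eqref{pole} and Proposition \ref{theta}(3) give
\[
u\leq(cn\kappa_g-2)\,r\log|t|+O(\log L)\longrightarrow-\infty .
\]
Hence $u$ extends subharmonically, first across $S'$ and then across $S$. As $\Delta u$ is a positive measure and $S\cup S'$ is countable, the function $v=u/k\not\equiv-\infty$ satisfies $\Delta v\geq\delta e^v$ on all of $\mathbb{C}$, with $\delta=2-c/2>0$.

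By Jensen's inequality, a mollification $\tilde v$ of $v$ satisfies the same inequality. The Ahlfors--Schwarz lemma on the disc of radius $\rho$ gives $e^{\tilde v(0)}\leq2/(\delta\rho^2)$. Letting $\rho\to\infty$ we reach a contradiction.

A toroidal compactification maps holomorphically to $\A_g(n)^*$, by the identity on $\A_g(n)$ and sending boundary to boundary. The second assertion follows because holomorphic maps decrease the Kobayashi pseudodistance.
\end{proof}

\subsection{Subvarieties of $\A_g(n)^*$}

On a subvariety we apply the construction behind $F_k$ to the generic tangent direction. We need the following theorem of F. Campana and M. P\u{a}un \cite{CP}: \emph{if $W$ is a projective manifold and a big line bundle admits a nonzero morphism to a positive tensor power of $\Omega_W^1$, then $W$ is of general type.}

\begin{theorem}\label{gt}
Suppose that $n\kappa_g>1/2$. Let $W$ be a connected projective manifold of positive dimension, $D$ a simple normal crossing divisor, and $f:W\setminus D\to\A_g(n)$ a morphism which is generically finite onto its image. Then $W$ is of general type. In particular, every irreducible subvariety of $\A_g(n)^*$ is of general type.
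\end{theorem}

\begin{proof}
The last assertion follows from the first by (P3), the monotonicity of $\kappa_g$ and resolution of singularities. In what follows, determinants of torsion free sheaves are taken in the reflexive sense. Morphisms of vector bundles need only be constructed outside codimension two.

\emph{Step 1: a big line bundle.} By (P2), $\lambda$ is big. So Proposition \ref{pseff} shows that
\[
2\lambda-R=\Big(2-\frac1{n\kappa_g}\Big)\lambda+\frac1{n\kappa_g}(\lambda-n\kappa_gR)
\]
is big. Let $K_0\subset E$ be the kernel of $\vartheta$. Then $-\det K_0$ is pseudoeffective \cite{Zuo}. Indeed, the curvature of the Hodge metric annihilates $K_0$. Hence for a local generator $s$ of $\det K_0$, the function $\log\|s\|$ is plurisubharmonic off $D$. By \eqref{Ybound} it is at most $O(\log L)$ near the smooth points of $D$, so it extends plurisubharmonically. It follows that the line bundle
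\[
\mathcal B=2\lambda-R-2\det K_0
\]
is big.

\emph{Step 2: the generic direction.} Let $\pi:P\to W$ be the bundle of lines of $T_W$, so that $\pi_*\mathcal O_P(k)=S^k\Omega_W^1$. Contracting $\vartheta$ with the tautological vector $v$ gives a symmetric bilinear form $\vartheta_v$ on $\pi^*E$ with values in $\mathcal O_P(1)(\pi^*D)$. Let $k\geq1$ be its generic rank, $K$ its kernel, and $Q=\pi^*E/K$. The subsheaves $\pi^*K_0\subset K\subset\pi^*E$ are saturated.

At a general point of $\pi^{-1}(D_i)$, the sheaf $K$ is a subbundle, $dt(v)\neq0$, and by \eqref{orbit}
\begin{equation}\label{thetav}
\vartheta_v=\frac{dt(v)}{2\pi i\,t}N+d\tau_0(v).
\end{equation}
The form induced by $\vartheta_v$ on $Q$ is generically nondegenerate. Since $N$ has rank $r_i$, its determinant has a pole of order at most $r_i$ along $\pi^{-1}(D_i)$. Thus this determinant is a nonzero morphism
\begin{equation}\label{first}
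(\det Q)^{\otimes2}(-\pi^*R)\longrightarrow\mathcal O_P(k).
\end{equation}

Next, let $s$ be a local section of $K$. By \eqref{thetav}, the equation $\vartheta_vs=0$ forces $Ns$ to be divisible by $t$. Hence $(\pi^*\vartheta)(s)$ has no pole. So $\pi^*\vartheta$ embeds $K/\pi^*K_0$ in $\pi^*(E^*\otimes\Omega^1_W)$. If $l\geq0$ is the rank of $K/\pi^*K_0$, we get a nonzero morphism
\begin{equation}\label{second}
\det(K/\pi^*K_0)\longrightarrow\pi^*(E^*\otimes\Omega_W^1)^{\otimes l}.
\end{equation}

\emph{Step 3: conclusion.} Tensor \eqref{first} with the square of \eqref{second}. The source is $\pi^*\mathcal B$. Pushing down to $W$, we obtain a nonzero morphism
\[
\mathcal B\otimes E^{\otimes2l}\longrightarrow S^k\Omega_W^1\otimes(\Omega_W^1)^{\otimes2l}\subset(\Omega_W^1)^{\otimes(k+2l)}.
\]
Let $\mathcal F$ be its image. The sheaf $\mathcal F\otimes\mathcal B^{-1}$ is a torsion free quotient of the nef bundle $E^{\otimes2l}$, so its determinant is pseudoeffective. Therefore $\det\mathcal F$ is big. It embeds in a positive tensor power of $\Omega_W^1$, and the theorem of Campana and P\u{a}un applies.
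\end{proof}

\subsection{The signature of a pair of pants of level $n$}

For curves of higher genus, Proposition \ref{pseff} will make the contribution of the boundary negligible. The remaining contribution is a signature, which we estimate here with constants independent of $g$.

Let $\omega$ be the standard symplectic form on $\mathbb{R}^{2g}$. A flat symplectic bundle $\mathbb V$ on a compact oriented surface $\Sigma$ has a signature $\sigma(\Sigma)$, namely that of the cup product on the image of $H^1(\Sigma,\partial\Sigma;\mathbb V)$ in $H^1(\Sigma;\mathbb V)$. By W. Meyer \cite{Meyer}, $\sigma$ is additive under gluing along circles and vanishes on annuli. Moreover, for a suitable overall sign convention, a pair of pants with boundary monodromies $A$, $B$, $(AB)^{-1}$ has the signature $\mu(A,B)$ of the quadratic form
\begin{equation}\label{meyer}
\omega\big(x+y,(1-B)y\big)\quad\text{on}\quad\{(x,y):(A^{-1}-1)x+(B-1)y=0\}.
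\end{equation}

Let $\varphi(A)$ be the signature of $x\mapsto\omega(x,Ax)$. It is a class function on $\Sp(2g,\mathbb{R})$, and $\varphi(A^{-1})=-\varphi(A)$. Hence
\[
\tilde\sigma(\Sigma):=\sigma(\Sigma)+\sum_{\gamma\subset\partial\Sigma}\varphi(\text{monodromy of }\gamma)
\]
is also additive and vanishes on annuli. Define a quadratic form on $\mathbb{R}^{2g}\oplus\mathbb{R}^{2g}$ by
\[
Q_{A,B}(p,s)=\omega(p,Ap)+\omega(s,Bs)+\omega\big((A+1)p,(B+1)s\big).
\]
The next identity is a version of the classical relation between Meyer's cocycle and the Maslov index; cf.\ \cite{BG}. Its advantage for us is that $Q_{1,1}=4\omega(p,s)$ is nondegenerate.

\begin{proposition}\label{pants}
A pair of pants with boundary monodromies $A,B,(AB)^{-1}\in\Gamma(n)$ has $\tilde\sigma=\sgn Q_{A,B}$. Moreover $|\sgn Q_{A,B}|\leq2\,\mathrm{rank}(B-1)$.
\end{proposition}

\begin{proof}
We use twice the elementary identity $\sgn Q=\sgn Q|_U+\sgn Q|_{U^\perp}$, valid for any real quadratic form $Q$ and any subspace $U$.

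Since $2/n$ is not an algebraic integer, no element of $\Gamma(n)$ has the eigenvalue $-1$. Put
\[
a=(A-1)(A+1)^{-1},\quad b=(B-1)(B+1)^{-1},\quad\alpha(x)=\omega(x,ax),\quad\beta(x)=\omega(x,bx).
\]
The bilinear forms $\omega(\cdot,a\,\cdot)$ and $\omega(\cdot,b\,\cdot)$ are symmetric. As $\alpha((A+1)p)=2\omega(p,Ap)$, we have $\sgn\alpha=\varphi(A)$. Likewise $\sgn\beta=\varphi(B)$.

In \eqref{meyer} substitute $u=(A^{-1}+1)x$ and $v=(B+1)y$. The constraint becomes $au=bv$, and the form becomes $-\frac12(\alpha(u)+\beta(v))$. The space $\{au=bv\}$ is the orthogonal of the antidiagonal with respect to $\alpha\oplus\beta$. Hence
\begin{equation}\label{s1}
\varphi(A)+\varphi(B)=\sgn(\alpha+\beta)-\mu(A,B).
\end{equation}

In the variables $x=(A+1)p$ and $y=(B+1)s$ we have $2Q_{A,B}=\alpha(x)+\beta(y)+2\omega(x,y)$. Its restriction to $\{x=y\}$ is $\alpha+\beta$. The orthogonal of this subspace is given by $(a-1)x+(b+1)y=0$, that is, by $p=Bs$. There $Q_{A,B}=-\omega(s,ABs)$. Hence
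\begin{equation}\label{s2}
\sgn Q_{A,B}=\sgn(\alpha+\beta)-\varphi(AB).
\end{equation}
Equations \eqref{s1} and \eqref{s2} give the first assertion. By \eqref{s2}, $\sgn Q_{A,1}=0$. The forms $Q_{A,B}$ and $Q_{A,1}$ agree on the subspace $\{Bs=s\}$, whose codimension is $\mathrm{rank}(B-1)$. This gives the second assertion.
\end{proof}

Let $d$ be the distance of the metric $\E_1$ on $\mathfrak{H}_g$.

\begin{proposition}\label{small}
Let $n>13$, $A,B\in\Gamma(n)$ and $\tau\in\mathfrak{H}_g$. If $d(\tau,A\tau)+d(\tau,B\tau)\leq\ell$, then
\[
|\sgn Q_{A,B}|\leq\frac{80\,\ell^2}{\log^2(n/13)}.
\]
\end{proposition}

\begin{proof}
For the polar forms we have $Q_{A,B}(z,z')=Q_{1,1}(z,(1+\frac14\Xi)z')$, where
\[
\Xi=\begin{pmatrix}(B^{-1}+1)(A+1)-4&B^{-1}-B\\A-A^{-1}&(A^{-1}+1)(B+1)-4\end{pmatrix}.
\]
Let $m$ be the number of nonzero eigenvalues of $\Xi$, counted with algebraic multiplicity. Since $\Xi$ is self-adjoint for $Q_{1,1}$, its generalized kernel and the complementary invariant subspace, of dimension $m$, are orthogonal for both forms. On the generalized kernel, $Q_{1,1}(\cdot,(1+t\Xi)\,\cdot)$ is nondegenerate for every real $t$, so its signature does not depend on $t$. As $\sgn Q_{1,1}=0$, we get
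\begin{equation}\label{2m}
|\sgn Q_{A,B}|\leq2m.
\end{equation}

The matrix $\Xi/n$ is integral, so the product of its nonzero eigenvalues is a nonzero integer. Thus the product of the nonzero eigenvalues of $\Xi$ has modulus at least $n^m$.

To bound this product from above, conjugate $A$ and $B$ by an element of $\Sp(2g,\mathbb{R})$ so that $\tau=iI$. Write $s_1\geq s_2\geq\cdots$ for singular values. A real symplectic matrix $\gamma$ has singular values $e^{\pm\rho_1},\dots,e^{\pm\rho_g}$ with $\sum\rho_j^2=d(iI,\gamma\cdot iI)^2$. Therefore each of $A^{\pm1}$, $B^{\pm1}$, $B^{-1}A$, $A^{-1}B$ satisfies $s_j\leq\exp(\ell/\sqrt j)$ for all $j$.

Now $\Xi+3$ is a sum of ten matrices $M_\nu$, each having a single nonzero block equal to one of these up to sign. The Ky Fan inequality $s_{10(j-1)+1}(\sum M_\nu)\leq\sum s_j(M_\nu)$ gives $s_j(\Xi)\leq13\exp(\ell\sqrt{10/j})$. By Weyl's inequality between eigenvalues and singular values,
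\[
n^m\leq\prod_{j=1}^ms_j(\Xi)\leq13^m\exp\big(2\ell\sqrt{10m}\big).
\]
Hence $m\leq40\ell^2/\log^2(n/13)$, and \eqref{2m} finishes the proof.
\end{proof}

\subsection{Curves of a given genus in $\A_g(n)^*$}

\begin{proposition}\label{eight}
For each $q\geq2$ there is a constant $c(q)$ with the following property. Let $C$ be a compact Riemann surface of genus $q$, let $S\subset C$ be finite, and let $C\setminus S$ carry a continuous conformal pseudometric of finite area $\mathfrak a$. Then $C\setminus S$ contains $2q-2$ disjoint figure eight curves such that:

(1) their regular neighborhoods are pairs of pants, whose complement in $C$ is a union of annuli;

(2) their lengths $\ell_i$ satisfy $\sum\ell_i^2\leq c(q)\,\mathfrak a$.
\end{proposition}

\begin{proof}
Give $C$ its hyperbolic metric. By Bers' theorem \cite[Chapter 5]{Buser}, it decomposes into pairs of pants $P_1,\dots,P_{2q-2}$ with geodesic boundaries of length at most a constant $b(q)$. Let $G=\{|z-1|=1\}\cup\{|z+1|=1\}$, and let $P_0\subset\mathbb{C}$ be the closed $\frac12$-neighborhood of $G$.

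Hyperbolic pairs of pants are parametrized by their three boundary lengths, length zero meaning a cusp. On compact subsets of the interior the metric depends continuously on these parameters \cite[Chapters 3 and 4]{Buser}. Since $[0,b(q)]^3$ is compact, there is $K=K(q)$ such that $P_0$ has a smooth $K$-quasiconformal embedding $\psi_i$ in the interior of each $P_i$, with three annuli as complement.

Write the given pseudometric as $\rho$ times the hyperbolic length element, and put $\chi_i=(\rho\circ\psi_i)\|d\psi_i\|$. Then $\int_{P_0}\chi_i^2\leq K\mathfrak a_i$, where $\mathfrak a_i$ is the area of $P_i$ for the pseudometric. For $|w|<\frac12$, the squared length of $\psi_i(G+w)$ is at most $4\pi\int_{G+w}\chi_i^2\,|dz|$. By Fubini's theorem, the mean of this quantity over $w$ is at most $64\pi K\mathfrak a_i$. For almost every $w$ the curve avoids $S$. So we may take $c(q)=64\pi K$.
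\end{proof}

\begin{theorem}\label{genus}
Let $n>13$. If a compact Riemann surface $C$ of genus $q\geq2$ has a nonconstant holomorphic map to $\A_g(n)^*$ for some $g$, then
\begin{equation}\label{final}
1\leq\frac{20\pi\,c(q)}{\log^2(n/13)}+\frac{2\pi e}{n}.
\end{equation}
In particular $n$ is bounded in terms of $q$ alone.
\end{theorem}

\begin{proof}
By (P3), after decreasing $g$ we have a nonconstant map $C\setminus S\to\A_g(n)$ with $S$ finite. We now write $\lambda$ and $R$ for the degrees of the corresponding divisor classes on $C$. By \eqref{E1}, \eqref{orbit} and Stokes' theorem, the pull-back of $\E_1$ has area $\pi\lambda>0$. By Propositions \ref{moment} and \ref{pseff},
\begin{equation}\label{Rsmall}
R\leq\frac{2\pi e}{n}\lambda .
\end{equation}

Let $\mathbb V$ be the weight one local system on $C\setminus S$, let $j:C\setminus S\to C$ be the inclusion, and let $\Sigma$ be $C$ with small discs around $S$ removed. The space on which $\sigma(\Sigma)$ is computed is $H^1(C,j_*\mathbb V)$. By S. Zucker \cite{Zucker}, $H^i(C,j_*\mathbb V)$ has a Hodge structure of weight $i+1$ with $\mathrm{Gr}_F^0=H^i(C,E^*)$, polarized for $i=1$ by the cup product.

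Put $\nu=h^0(C,E^*)$, so that $H^0(C,j_*\mathbb V)$ and its dual $H^2(C,j_*\mathbb V)$ have dimension $2\nu$. The Euler characteristic of $j_*\mathbb V$ is $2g(2-2q)-R$. Together with the Riemann--Roch theorem this gives
\[
\dim H^1(C,j_*\mathbb V)=4g(q-1)+R+4\nu,\qquad h^{0,2}=\lambda+g(q-1)+\nu .
\]
By the Hodge--Riemann relations,
\begin{equation}\label{sig}
\pm\sigma(\Sigma)=4h^{0,2}-\dim H^1(C,j_*\mathbb V)=4\lambda-R.
\end{equation}
By (P1), the monodromy $T$ at a point of toric rank $r$ satisfies $\mathrm{rank}(T-1)=|\varphi(T)|=r$. Hence \eqref{sig} implies
\begin{equation}\label{lower}
4\lambda\leq|\tilde\sigma(\Sigma)|+2R .
\end{equation}

Apply Proposition \ref{eight} to the pull-back of $\E_1$, and take the regular neighborhoods and the removed discs to be disjoint. The two lobes of the $i$-th figure eight, suitably oriented, give boundary monodromies $A_i,B_i$ of its neighborhood. If $\tau_i$ is the corresponding lift of the double point, then $d(\tau_i,A_i\tau_i)+d(\tau_i,B_i\tau_i)\leq\ell_i$. By Propositions \ref{pants} and \ref{small}, these $2q-2$ pairs of pants contribute at most $80\pi c(q)\lambda/\log^2(n/13)$ to $|\tilde\sigma(\Sigma)|$.

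The rest of $\Sigma$ consists of annuli with discs removed. It can be cut into annuli and pairs of pants, one pair for each point of $S$, having the circle around that point as a boundary component. By Proposition \ref{pants} these pieces contribute at most $2R$. With \eqref{lower} we obtain
\[
4\lambda\leq\frac{80\pi\,c(q)\,\lambda}{\log^2(n/13)}+4R .
\]
Inserting \eqref{Rsmall} and dividing by $4\lambda$ gives \eqref{final}.
\end{proof}

\begin{remark}\label{zarhin}
It remains to pass to arbitrary abelian varieties. Let $X$ be an abelian variety over a complex function field, with all $n$-torsion points rational. By the Weil pairing, the dual $\widehat X$ has the same property. By Zarhin's trick \cite{Zarhin}, $X^4\times\widehat X^4$ has a principal polarization. It therefore defines a morphism from a dense open subset of the base to the fine moduli space $\A_{8\dim X}(n)$.

If the Kodaira--Spencer map of $X$ is generically injective, this morphism is generically finite onto its image, and Theorem \ref{gt} gives Theorem \ref{main2}(2). If the morphism is constant, then $X^4\times\widehat X^4$ is constant, and so is $X$ by the rigidity of abelian subvarieties. Hence Theorem \ref{main3}(1) implies Theorem \ref{main3}(2).
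\end{remark}

\end{document}
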